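\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[a4paper,hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thrm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\renewcommand{\themainthm}{\Alph{mainthm}}
\renewcommand{\refname}{Bibliography}

\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Hur}{\mathcal H}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\oK}{\overline{K}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[A projective group with infinitely generated centre]{A projective surface whose fundamental group has infinitely generated centre}
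\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The centre of a K\"ahler group need not be finitely generated: we exhibit a smooth complex projective surface for which it is free abelian of infinite rank. The same example shows that a finitely generated solvable normal subgroup of a K\"ahler group need not be virtually nilpotent. It also leads to a K\"ahler group whose outer automorphism group is not finitely generated.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

P.~Hall discovered in \cite{Hall} that a finitely generated solvable group can have a centre of infinite rank. Finitely presented groups with infinitely generated centre were found much later by Remeslennikov \cite{Rem} and Abels \cite{Abels}, and Ould Houcine \cite{OH} proved that the centre of a finitely presented group can contain any countable abelian group. Can the centre be infinitely generated for a \emph{K\"ahler group}, that is, for the fundamental group of a compact K\"ahler manifold? This question is an instance of Serre's realisation problem, and to our knowledge it has not been answered.

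The known results point towards finite generation. Arapura and Nori \cite{AN} excluded solvable matrix groups such as that of Abels, and Delzant \cite{Delzant} proved that every solvable K\"ahler group is virtually nilpotent; see \cite{Rogov} for the quasi-projective case. The standard K\"ahler groups with infinite centre, such as the nilpotent groups of \cite{Campana, CT}, have finitely generated centre. One could therefore hope that Delzant's theorem extends to solvable normal subgroups, and that these are always finitely generated and virtually nilpotent.

Both parts of this hope fail, already for surfaces.

\begin{mainthm}\label{main}
There is a smooth complex projective surface $X$ such that the centre of $\pi_1(X)$ is free abelian of countably infinite rank. Moreover, there is an exact sequence
\[
1 \to \Lambda \to \pi_1(X) \to \pi_1(B) \to 1,
\]
where $B$ is a curve of genus at least $2$ and $\Lambda$ is a finitely generated solvable group containing the wreath product $\Z \wr \Z$.
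\end{mainthm}

\begin{maincor}\label{maincor}
Let $X$ be the surface constructed for Theorem \ref{main}, and let $E$ be an elliptic curve.
\begin{enumerate}
\item The group $\Out(\pi_1(X \times E))$ is not finitely generated.
\item The centre of the \'etale fundamental group of $X$ is not topologically finitely generated.
\end{enumerate}
\end{maincor}

The surface $X$ is fibred over $B$ in curves of genus $5$, each of which is a triple cover of one fixed elliptic curve $E$. The group $\Lambda$ is the image of the fundamental group of a fibre. We choose the family so that its monodromy is as large as possible, while the only degenerations are those in which a subsurface contracted by the map to $E$ is pinched off. The centre then has a basis indexed by the pairs $\{g, g^{-1}\}$ of non-trivial elements of $\pi_1(E)$.

A few comments place the result and its proof in context.
\begin{itemize}
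\item The method of producing projective groups from fibred surfaces, by dividing a surface group by the monodromy orbits of vanishing cycles, was developed by Bogomolov and Katzarkov \cite{BK}. This is the closest earlier work. They impose torsion relations, whereas we kill certain separating curves.
\item The group $\Lambda$ is centre-by-metabelian, like the groups in \cite{Hall}. We prove centrality by computing the same commutator in two commuting subgroups. This is modelled on the calculus of Steinberg groups \cite[Section 5]{Milnor}. Matrix groups in which a large Levi factor acts on a nilpotent group with infinitely generated centre appear in \cite{Cornulier}.
\item A finitely presented group with infinitely generated automorphism group was found by Lewin \cite{Lewin}. By the Lefschetz hyperplane theorem, the group $\pi_1(X \times E)$ of Corollary \ref{maincor} is also the fundamental group of a smooth projective surface.
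\item We do not determine which abelian groups are centres of K\"ahler groups. For instance, we do not know whether $\Q$ occurs.
\end{itemize}

Here is the plan of the paper. Section \ref{prelim} contains the topological tools. In subsection \ref{inv subsec} we define the invariants that detect central elements. In subsection \ref{exact subsec} we describe the fundamental group of a fibred surface. Subsection \ref{push subsec} contains a lemma on mapping classes.

The example is built and studied in section \ref{constr}. We construct $X$ in subsection \ref{surface subsec} and find enough elements of its monodromy group in subsection \ref{mon subsec}. These are used in subsection \ref{solv subsec} to determine the structure of $\Lambda$. Theorem \ref{main} is proved in subsection \ref{centre subsec}, and Corollary \ref{maincor} in subsection \ref{cor subsec}.

\section{Technical preliminaries}\label{prelim}

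We write ${}^wx=wxw^{-1}$ and $[x,y]=xyx^{-1}y^{-1}$. For a compact oriented surface $\Sigma$, the group $\Mod(\Sigma)$ consists of the isotopy classes of orientation-preserving homeomorphisms that fix the boundary pointwise. Standard facts on these groups can be found in \cite{FM}.

\subsection{Invariants of commutators}\label{inv subsec}

Let $S$ be a closed oriented surface and $\Pi=\pi_1(S)$. Let $\phi \colon \Pi \to L$ be a surjection onto a group $L \simeq \Z^2$, which we write multiplicatively. Denote by $K$ the kernel of $\phi$ and by $\widehat S \to S$ the corresponding cover. The $\Z[L]$-module
\[
M:=K/[K,K]=H_1(\widehat S, \Z)
\]
carries the $L$-invariant intersection form $u \cdot v$.

\begin{lemma}\label{no fixed}
If $g \in L$ is non-trivial and $u \in M$ satisfies $gu=u$, then $u=0$.
\end{lemma}
\begin{proof}
For any $v \in M$ one has $u \cdot v=g^nu \cdot v$, and this vanishes for large $n$ because the supports become disjoint. By Poincar\'e duality, $u$ lies in the kernel of $H^1_c(\widehat S, \Z) \to H^1(\widehat S, \Z)$. This kernel is zero, since $\widehat S$, like $\Z^2$, has one end.
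\end{proof}

For a non-trivial $g \in L$ consider the bilinear form
\[
\omega_g(u,v):=gu \cdot v+u \cdot gv .
\]
It is alternating, and $\omega_g=\omega_{g^{-1}}$. The group $K$ is free, so the commutator map identifies $\bigwedge^2M$ with $[K,K]/[K,[K,K]]$. Hence there is a unique homomorphism
\[
\zeta_g \colon [K,K] \to \Z, \qquad \zeta_g([x,y])=\omega_g(x,y).
\]
Here and below an element of $K$ and its class in $M$ are denoted by the same letter.

Call a simple closed curve on $S$ \emph{inert} if it bounds a connected subsurface $S_0$ such that $\phi$ is trivial on $\pi_1(S_0)$.

\begin{lemma}\label{zeta}
Let $g \in L$ be non-trivial.
\begin{enumerate}
\item Let $\theta \in \Aut(\Pi)$ represent an element of $\Mod(S)$ and satisfy $\phi \circ \theta=\phi$. Then $\zeta_g \circ \theta=\zeta_g$ on $[K,K]$.
\item Every element of $\Pi$ freely homotopic to an inert curve lies in $[K,K]$ and is annihilated by $\zeta_g$.
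\end{enumerate}
\end{lemma}
\begin{proof}
(1) The action of $\theta$ on $M$ is induced by an orientation-preserving homeomorphism of $\widehat S$ that commutes with $L$. So it preserves $\omega_g$.

(2) Such an element is a product of commutators $[x_i,y_i]$, where the loops $x_i$ and $y_i$ come from $S_0$ and their classes in $M$ are carried by one lift of $S_0$. This lift is disjoint from its translates by $g^{\pm 1}$. Thus $\omega_g(x_i,y_i)=0$.
\end{proof}

\subsection{Fundamental groups of fibred surfaces}\label{exact subsec}

The next lemma is well known, cf.\ \cite[Section 2]{BK}.

\begin{lemma}\label{exact}
Let $f \colon X \to B$ be a morphism from a smooth projective surface onto a smooth curve of positive genus, with connected reduced nodal fibres. Let $S$ be a smooth fibre. Let $R \subset \pi_1(S)$ be the normal subgroup generated by all vanishing cycles, transported to $S$ along all paths of regular values. Then there is an exact sequence
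\[
1 \to \pi_1(S)/R \to \pi_1(X) \to \pi_1(B) \to 1.
\]
Conjugation by any element of $\pi_1(X)$ acts on $\pi_1(S)/R$ through an automorphism of $\pi_1(S)$ that represents an element of the monodromy group.
\end{lemma}
\begin{proof}
The fibres are connected, so $f_*$ is onto. Its kernel is the fundamental group of $X'=X \times_B \widetilde B$, where $\widetilde B$ is the universal cover of $B$. Exhaust $\widetilde B$ by closed discs with no critical values on the boundary. The preimage of such a disc is homotopy equivalent to $S$ with $2$-cells attached along vanishing cycles. Hence $\pi_1(S) \to \pi_1(X')$ is onto and its kernel lies in $R$. Conversely, every vanishing cycle is contractible in $X'$.

For the last assertion, represent an element of $\pi_1(X)$ by a loop that avoids the singular fibres.
\end{proof}

To choose the base curve we use the following form of Bertini's theorem.

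\begin{thrm}[{\cite[Theorem 1.1]{FL}}]\label{bertini}
Let $j \colon V \to \PP^N$ be a morphism from an irreducible complex variety, and let $P \subset \PP^N$ be a general linear subspace of codimension less than $\dim \overline{j(V)}$. Then $j^{-1}(P)$ is irreducible. If $V$ is smooth, the map $\pi_1(j^{-1}(P)) \to \pi_1(V)$ is surjective.
\end{thrm}

\subsection{A handle pushing lemma}\label{push subsec}

Suppose that
\[
S=\Sigma \cup T_1 \cup T_2 \cup T_3,
\]
where $\Sigma$ is a connected surface with three boundary circles and $T_1, T_2, T_3$ are copies of a one-holed torus $T$, glued to these circles. For a path $h$ in $T$ we denote its copy in $T_k$ by $h_k$. Let $\Gamma \subseteq \Mod(S)$ be a subgroup that contains the image of $\Mod(\Sigma)$.

Let $c$ be a co-oriented non-separating simple closed curve in $\Sigma$. Remove an annular neighbourhood of $c$ (the \emph{tube}) and cap the new boundary circles by two discs (the \emph{feet}), which are ordered by the co-orientation. This gives a closed surface $S_c=\Sigma_c \cup T_1 \cup T_2 \cup T_3$ with $\Sigma_c$ connected.

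Let $\Conf_2$ denote the space of ordered pairs of distinct points. A loop in $\Conf_2(S_c)$ based at the centres of the feet extends to an isotopy of $S_c$ whose final map is the identity on the feet. Putting the tube back, we get an element of $\Mod(S)$, the \emph{push} along this loop. It is well defined up to a power of the Dehn twist about $c$, and this twist lies in $\Gamma$. So the loops whose push lies in $\Gamma$ form a subgroup of $\pi_1(\Conf_2(S_c))$. It contains all loops in $\Conf_2(\Sigma_c)$.

Call a path in $\Conf_2(S_c)$ with both ends in $\Conf_2(\Sigma_c)$ \emph{allowed} if it belongs to this subgroup after it is closed up by paths in $\Conf_2(\Sigma_c)$. This does not depend on the closing paths. Allowed paths are stable under concatenation, reversal, and homotopies that keep the ends in $\Conf_2(\Sigma_c)$.

If $c$ lies in a one-holed torus $U \subset \Sigma$, then $U$ turns into a disc in $S_c$ containing both feet. Carrying this disc along a loop, we obtain the \emph{push of the handle $U$} along that loop.

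\begin{lemma}\label{push}
Let $h$ be a properly embedded arc in $T$. Suppose that the paths $(h_k,h_l)$ are allowed for all $k \neq l$. Then the push of $U$ along any loop that consists of one of the arcs $h_k$ and of paths in $\Sigma_c$ belongs to $\Gamma$.
\end{lemma}
\begin{proof}
Let $\{k,l,m\}=\{1,2,3\}$, and let $h_i$ run from $o_i$ to $o'_i$. Choose disjoint properly embedded arcs in $\Sigma_c$, namely $\sigma$ from $o_l$ to $o_k$ and $\tau$ from $o'_k$ to $o'_m$. The path
\[
(h_k,h_l)\cdot(\tau, o'_l)\cdot(h_m,h_l)^{-1}\cdot(o_m,\sigma)\cdot(h_m,h_k)
\]
is allowed. During the last three steps the first point stays in $T_m$ and the second stays outside $T_m$, so we may cancel $h_m^{-1}$ against $h_m$. Similarly, the first point never meets $T_l$, so we may cancel $h_l$ against $h_l^{-1}$. Therefore
\[
(h_k\tau, o_l)\cdot(o'_m,\sigma h_k)
\]
is allowed.

In this path both points move along the embedded arc $\sigma h_k \tau$, the first ahead of the second. The space of such pairs of points on an interval is convex. So the path is homotopic, with ends in $\Conf_2(\Sigma_c)$, to one in which the two points pass through $h_k$ close together. This is the motion of a small disc containing both feet, up to a rotation of the disc. The rotation can be performed inside $\Sigma_c$.
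\end{proof}

\section{The construction}\label{constr}

\subsection{The surface}\label{surface subsec}

Fix an elliptic curve $E$ and put $L=\pi_1(E)$. For $n \in \{6,8\}$ let $\Hur_n$ be the Hurwitz space of connected triple covers $C \to E$ with $n$ simple branch points. The genus of $C$ is $n/2+1$. Such a cover has monodromy group $\mathfrak S_3$ and no automorphisms. So $\Hur_n$ is a finite \'etale cover of the unordered configuration space of $E$, and it carries a universal family, see \cite[Section 2]{Kanev}. By \cite{GHS}, the space of simply branched covers of a fixed curve with degree $d$, monodromy group $\mathfrak S_d$ and a given number $n \ge 2d$ of branch points is irreducible. Hence $\Hur_6$ and $\Hur_8$ are irreducible.

Let $\mathcal A_5^* \subset \PP^N$ be the Satake compactification of the moduli space of principally polarised abelian fivefolds. The Torelli map extends to a morphism $J \colon \overline{M}_5 \to \mathcal A_5^*$, which sends a stable curve to the Jacobian of its normalisation \cite{Namikawa}. We use the same letter for the induced map on $\Hur_8$, and put
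\[
V:=\overline{J(\Hur_8)} \subset \mathcal A_5^*.
\]
Up to translations, a curve has only finitely many maps of degree $3$ to $E$. By the Torelli theorem, the non-empty fibres of $J$ on $\Hur_8$ are therefore curves, and $\dim V=7$. For the same reason the Jacobians of the curves in $\Hur_6$ depend on $5$ parameters.

We recall how covers degenerate \cite[Section 4]{HM}, \cite{ACV}. Take a family over a punctured neighbourhood of a point on a curve. After a finite base change it extends to a family of nodal curves mapping to $E$, whose central fibre is an \emph{admissible cover} $C_0 \to Y_0$. Here $Y_0$ is a stable $8$-pointed curve, obtained by attaching trees of rational curves to $E$. The nodes of $C_0$ are the preimages of the nodes of $Y_0$, and the two branches at each node have the same ramification index. Away from the nodes, the cover is simply branched over the marked points and unramified elsewhere.

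Suppose that $Y_0=E \cup \PP^1$ has one node. Then exactly one component of $C_0$ over $\PP^1$ has degree greater than one. If this component has only one point over the node, we call it a \emph{tail} and say that $C_0$ is of \emph{tail type}. In that case the part of $C_0$ over $E$ is connected and ramified, so it has genus at least $2$.

\begin{lemma}\label{bad}
There is a closed subset $\mathcal B \subset \mathcal A_5^*$ of dimension at most $5$ with the following property. If $Y_0$ is singular and $J(C_0) \notin \mathcal B$, then $C_0$ is of tail type, and a tail of genus one has degree two.
\end{lemma}
\begin{proof}
Admissible covers fall into finitely many algebraic families, according to their combinatorial type. For each of the types to be excluded, we check that the normalisation of $C_0$ depends on at most $5$ parameters.

If $Y_0$ has $r$ nodes, then as a pointed curve it has $7-r$ moduli. It determines the normalisation of $C_0$ up to finitely many choices. This settles the case $r \ge 2$.

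Let $Y_0=E \cup \PP^1$, with $k$ marked points on $\PP^1$, where $2 \le k \le 8$. Denote by $C_E$ and $C_P$ the smooth, possibly disconnected, curves over the two components. There are three cases to exclude.
\begin{itemize}
\item \emph{There is no ramification over the node.} Then $C_E$ has at most $\max(7-k,0)$ moduli and $C_P$ has at most $\max(k-3,0)$. The sum is at most $5$.
\item \emph{The ramification over the node has type $(2,1)$, and $C_P$ is connected.} If $t$ is the genus of $C_P$, then $k=2t+3$, so $t \le 2$. The curve $C_E$ has at most $8-k=5-2t$ moduli. Curves of genus $t=0,1,2$ have $0,1,3$ moduli. The sums are $5,4,4$.
\item \emph{There is a tail of degree three and genus one.} Then $k=4$, and there are at most $4+1$ moduli.
\end{itemize}
All the remaining covers are as in the statement.
\end{proof}

\begin{lemma}\label{good}
The variety $V$ contains the $6$-dimensional constructible set $\mathcal T$ of products $J(C') \times E'$, where $C' \in \Hur_6$ and $E'$ is any elliptic curve.
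\end{lemma}
\begin{proof}
Write $E'$ as $y^2=(x-w_1)(x-w_2)(x-w_3)$. Replace one branch point $p$ of $C' \to E$ by the three points $p+\varepsilon w_i$, each with the same monodromy as $p$. This gives covers in $\Hur_8$. Their stable limit as $\varepsilon \to 0$ is $C'$ with the tail $E'$.
\end{proof}

Let $q \colon S \to E$ be a point of $\Hur_8$. Put $\Pi=\pi_1(S)$ and $\phi=q_* \colon \Pi \to L$. The map $\phi$ is onto, because $q$ is ramified and has prime degree. Let $\Gamma \subset \Mod(S)$ be the monodromy group of the universal family over $\Hur_8$, and let $\Gamma_* \subset \Aut(\Pi)$ be its preimage. Since the whole family maps to $E$, the group $\Gamma_*$ preserves $\phi$. We identify any other fibre with $S$ by a path in $\Hur_8$. This is well defined up to $\Gamma$.

\begin{prop}\label{surface}
There is a smooth projective surface $X$ with a fibration $f \colon X \to B$ as in Lemma \ref{exact}, such that $B$ has genus at least $2$ and the following hold:
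\begin{enumerate}
\item over a dense open subset of $B$ the family is induced from $\Hur_8$, and its monodromy group is the whole of $\Gamma$;
\item all vanishing cycles are inert;
\item at some point of $B$ the limit admissible cover has a tail of genus one and degree two.
\end{enumerate}
\end{prop}
\begin{proof}
Let $P \subset \PP^N$ be a general linear subspace of codimension $6$. It misses $\mathcal B$ and meets $\mathcal T$. By Theorem \ref{bertini}, $V \cap P$ is an irreducible curve and $W=J^{-1}(P) \subset \Hur_8$ is a smooth irreducible surface whose fundamental group surjects onto $\pi_1(\Hur_8)$. The surface $W$ dominates $V \cap P$. Embed $W$ in a projective space and take a general hyperplane section $B_0 \subset W$. This is a smooth irreducible curve that dominates $V \cap P$, and $\pi_1(B_0) \to \pi_1(\Hur_8)$ is onto. Its smooth completion $\overline{B}_0$ maps onto $V \cap P$.

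Choose a rational function $u$ on $\overline{B}_0$ with simple zeros at all points of $\overline{B}_0 \setminus B_0$ and at five or more points of $B_0$. Let $B \to \overline{B}_0$ be the cover given by $\sqrt[n]{u}$, with $n$ sufficiently divisible. Then $B$ has genus at least $2$, and the family of curves extends to a stable family over $B$. We define $X$ as the minimal resolution of its total space. The resolution replaces some nodes by chains of rational curves, so the fibres remain reduced and nodal, and the vanishing cycles are unchanged up to isotopy.

Let $B^{\circ} \subset B$ be the preimage of $B_0$. The map $B^{\circ} \to B_0$ is totally ramified at a point, so it does not factor through a non-trivial unramified cover. Hence it is surjective on fundamental groups. This proves (1).

Since $P$ misses $\mathcal B$, all singular fibres come from admissible covers of tail type. The vanishing cycle of such a fibre bounds the subsurface that degenerates to the tail. The tail is contracted by the map to $E$, so this subsurface maps into a small disc. This proves (2).

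Finally, some point of $B$ maps to $\mathcal T$. The Jacobian of the corresponding limit is a product of indecomposable factors of dimensions $4$ and $1$. So the limit is singular, hence of tail type, and its tail has genus one. By Lemma \ref{bad} the tail has degree two.
\end{proof}

From now on $X$ is this surface and $G:=\pi_1(X)$. Lemma \ref{exact} gives an exact sequence
\begin{equation}\label{seq}
1 \to \Lambda \to G \to \pi_1(B) \to 1, \qquad \Lambda=\Pi/R,
\end{equation}
where $R$ is generated by inert curves and is invariant under $\Gamma_*$.

\subsection{Monodromy}\label{mon subsec}

We are free to choose the base point $q \in \Hur_8$. Let $D \subset E$ be a closed disc, and let $T$ be the closure of its complement. We take the cover that is trivial over $T$ and has eight branch points in $D$, with monodromies
\[
(12),\ (12),\ (12),\ (12),\ (13),\ (13),\ (23),\ (23).
\]
Then $S=\Sigma \cup T_1 \cup T_2 \cup T_3$, where $\Sigma=q^{-1}(D)$ is a connected surface of genus $2$ with three boundary circles, and $q$ identifies each $T_k$ with $T$.

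Elements of $\Gamma$ are obtained as follows. Let $\psi_t$ be an isotopy of $E$ starting at the identity, and suppose that $\psi_1$ lifts to a homeomorphism of $S$. Then the covers $\psi_t \circ q$ form a loop in $\Hur_8$, so the lift belongs to $\Gamma$.

The first part of the next lemma is classical, and the second is a special case of a theorem of Montesinos and Morton \cite{MM}. In genus two both have a short proof.

\begin{lemma}\label{disc}
\begin{enumerate}
\item Any cover in $\Hur_8$ that is trivial over $T$ can be joined to $q$ by moving the branch points inside $D$.
\item The group $\Gamma$ contains the image of $\Mod(\Sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify the interior of $D$ with $\CC$ by an orientation-preserving homeomorphism. Let $\mathcal P$ be the space of connected triple covers of $\PP^1$ with eight simple branch points in $\CC$, together with an ordering $p_1,p_2,p_3$ of the points over $\infty$. On a curve of genus two one has $h^0(p_1+p_2+p_3)=2$. So $\mathcal P$ is a torsor under the affine group of $\CC$ over a dense open substack of $\mathcal M_{2,3}$. In particular $\mathcal P$ is connected, which proves (1).

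It also follows that $\pi_1(\mathcal P)$ surjects onto the pure mapping class group of a genus two surface with three marked points. This group is the quotient of $\Mod(\Sigma)$ by the boundary twists, which are central. So the subgroup of $\Mod(\Sigma)$ formed by lifts of braids in $D$ generates $\Mod(\Sigma)$ together with the centre, and is therefore normal. It contains a Dehn twist about a non-separating curve, namely the lift of the half-twist exchanging the first two branch points. Such twists are all conjugate, and in genus two they generate $\Mod(\Sigma)$ \cite[Corollary 4.16]{FM}. This proves (2).
\end{proof}

We are now in the situation of subsection \ref{push subsec}.

\begin{lemma}\label{tubes}
Let $c \subset \Sigma$ be any co-oriented non-separating curve, and let $h$ be a properly embedded arc in $T$. Then $(h_k,h_l)$ is allowed for all $k \neq l$.
\end{lemma}
\begin{proof}
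The group $\Mod(\Sigma)$ acts transitively on co-oriented non-separating curves, and it acts trivially on the tori $T_i$. By Lemma \ref{disc}, for given $k$ and $l$ it is enough to treat one curve $c$.

Let $D' \subset D$ be a disc around two consecutive branch points with monodromy $(kl)$. Its preimage is the disjoint union of a disc and an annulus, and we take for $c$ the core of the annulus. The surface $S_c$ is the triple cover of $E$ obtained by forgetting these two branch points. The remaining transpositions still generate $\mathfrak S_3$, so $c$ is non-separating. The feet are the preimages of $D'$ on the sheets $k$ and $l$.

Carry $D'$ to $\partial D$, along $h$, and back, by an isotopy of $E$ that fixes the other six branch points. This isotopy lifts to $S_c$. Since the cover is trivial over $T$, each preimage of $D'$ returns to its place. The feet travel along $(h_k,h_l)$, closed up by paths in $\Conf_2(\Sigma_c)$. The resulting push is a homeomorphism of $S$ that covers the final map of the isotopy of $E$. So it lies in $\Gamma$.
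\end{proof}

Choose a subsurface $\Sigma_0 \subset \Sigma$ of genus two with one boundary circle, a base point $s \in \partial \Sigma_0$, and two disjoint one-holed tori $U_1, U_2$ in the interior of $\Sigma_0$.

\begin{lemma}\label{tori}
The boundary of every one-holed torus in $\Sigma$ belongs to $R$.
\end{lemma}
\begin{proof}
All such tori are equivalent under $\Mod(\Sigma)$, and $R$ is $\Gamma_*$-invariant. So it is enough to find one of them with boundary in $R$.

Take a smooth fibre $C \to E$ near the point given by Proposition \ref{surface}(3). Three of its branch points lie in a small disc $D'$. The preimage of $D'$ consists of a disc and a one-holed torus $U$, and $\partial U$ is a vanishing cycle. Replacing the three points by a single one, we obtain a cover in $\Hur_6$. Since $\Hur_6$ is connected, this cover can be joined to one that is trivial over $T$. Let $D'$ follow the corresponding branch point along this path. We get a path in $\Hur_8$ that ends at a cover which is trivial over $T$ and in which $U$ lies over $D$. By Lemma \ref{disc}(1) we can continue the path to $q$ while keeping $U$ over $D$.
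\end{proof}

Pinching $\partial U_1$ and $\partial U_2$ turns $S$ into a surface $\overline S$ of genus three with two closed tori attached. Hence
\[
\Pi/\langle\langle \partial U_1, \partial U_2 \rangle\rangle=A_1 * A_2 * F, \qquad A_j=\langle \alpha_j,\beta_j\rangle \simeq \Z^2, \quad F=\pi_1(\overline S).
\]
Here $\alpha_j, \beta_j$ are simple loops in $U_j$ that meet once, with $\alpha_j \cdot \beta_j=1$, joined to $s$ inside $\Sigma_0$. Choose two simple loops $a,b$ generating $\pi_1(T)$, based on $\partial T$. Their lifts $a_k,b_k$, joined to $s$ inside $\Sigma \setminus \Sigma_0$, generate $F$. The map $\phi$ is trivial on $A_1$ and $A_2$. Its kernel $F_0$ on $F$ is normally generated by the set
\[
\mathcal E=\{\,a_ka_l^{-1},\ b_kb_l^{-1},\ [a_k,b_k] \ \mid \ k \neq l\,\}.
\]

By Lemma \ref{tori}, $\Lambda$ is a quotient of $A_1*A_2*F$. We keep the same notation for the images in $\Lambda$, and put
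\[
N_j:=\langle\, {}^wA_j \mid w \in F \,\rangle \subseteq \Lambda .
\]

\begin{prop}\label{autos}
The subgroups $A_1$ and $A_2$ commute in $\Lambda$. Moreover, $\Lambda$ has the following automorphisms, all of which preserve $\phi$.
\begin{enumerate}
\item For every element of $\operatorname{Sp}_4(\Z)$, an automorphism that fixes $F$ pointwise and acts by this element on the generators $\alpha_1,\beta_1,\alpha_2,\beta_2$ of the abelian group $A_1A_2$.
\item For every $w \in F$ and $j \in \{1,2\}$, an automorphism $\mu_j^w$ that conjugates $A_j$ by $w$ and fixes $A_{3-j}$ and $F$ pointwise.
\item For every $e \in \mathcal E$, an automorphism $\theta_e$ that fixes $A_2$ pointwise and satisfies $\theta_e(\beta_1) \in N_1e$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\{u,v\}=\{\alpha_1,\beta_1\}$ and $x \in \{\alpha_2,\beta_2\}$. Form the band sum of the curves $v$ and $x$ along an arc in $\Sigma_0$ that avoids $u$ and crosses each of $\partial U_1$, $\partial U_2$ once. It is a simple curve meeting $u$ once, so the two curves span a one-holed torus. Based at the intersection point, it represents $v \cdot {}^yx^{\pm1}$ in $\Lambda$, for some $y \in A_1$. By Lemma \ref{tori} this element commutes with $u$. Since $A_1$ is abelian, $x$ commutes with $u$.

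All the required automorphisms come from $\Gamma_*$, which acts on $\Lambda$ and preserves $\phi$.

(1) The group $\Mod(\Sigma_0)$ fixes $F$, and it acts on $H_1(\Sigma_0,\Z)$ through the whole symplectic group. It maps into $\Gamma$ by Lemma \ref{disc}.

(2) Open up the loop $a$ or $b$ at its base point to get a properly embedded arc $h$. By Lemmas \ref{tubes} and \ref{push}, the pushes of the handle $U_j$ along $a_k$ and $b_k$ lie in $\Gamma$. On the pinched surface such a push drags the attaching point of the $j$-th torus along the loop, by an isotopy of $\overline S$ that fixes $s$ and the other attaching point. So it induces $\mu_j^w$ for a generator $w$ of $F$. The general case follows by composing these automorphisms and their inverses.

(3) Let $c \subset U_1$ be the curve $\alpha_1$, and let $U_2^+$ be the union of $U_2$ and the arc joining it to $s$. There is an allowed loop $(\gamma_1,\gamma_2)$ in $\Conf_2(S_c \setminus U_2^+)$ whose components represent any one of the pairs
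\[
(a_k,a_l), \qquad (b_k,b_l), \qquad ([a_k,b_k],1)
\]
in $F$. For the first two, close up the paths of Lemma \ref{tubes} inside $\Sigma_c \setminus U_2^+$. The third is represented inside $\Sigma_c \setminus U_2^+$, since $[a_k,b_k]$ is a loop around $\partial T_k$.

The push $\theta$ along $(\gamma_1,\gamma_2)$ can be chosen to fix $U_2^+$ pointwise. So it fixes $A_2$, and $\theta(\beta_1)$ lies in $A_1 * F$. The loop $\beta_1$ runs from $s$ to the first foot, through the tube, and from the second foot back to $s$. The push prolongs the first of these paths by $\gamma_1$ and precedes the last one by $\gamma_2^{-1}$. Hence the retraction $A_1*F \to F$ sends $\theta(\beta_1)$ to $\gamma_1\gamma_2^{-1}$, which is the required element of $\mathcal E$. The kernel of the retraction maps onto $N_1$.
\end{proof}

\subsection{$\Lambda$ is solvable}\label{solv subsec}

We use the notation of subsection \ref{inv subsec}. By Lemma \ref{zeta}(2), the group $R$ lies in $[K,K]$ and is annihilated by all the $\zeta_g$. Put
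\[
\oK:=K/R, \qquad Z:=[\oK,\oK].
\]
Then $\Lambda/\oK=L$ and $\oK/Z=M$, and the homomorphisms $\zeta_g$ descend to $Z$. The rest of this subsection is a computation based on Proposition \ref{autos}.

\begin{prop}\label{structure}
The group $Z$ is central in $\Lambda$. For $w \in F$ the element $[\alpha_2,{}^w\beta_2]$ depends only on $g=\phi(w)$; denote it by $z_g$. The elements $z_g$ generate $Z$, and they satisfy $z_1=1$ and $z_g=z_{g^{-1}}$.
\end{prop}
\begin{proof}
\textbf{Step 1. The groups $N_1$ and $N_2$ commute.} Apply $\mu_1^{w}\mu_2^{w'}$ to the relation $[A_1,A_2]=1$. This gives $[N_1,N_2]=1$. In particular $N_1$ and $N_2$ are normal in $\Lambda$. Put $N=N_1N_2$. Then $\Lambda=NF$ and $\oK=NF_0$.

\medskip
\textbf{Step 2. The group $F_0$ centralises $N$.} Let $e \in \mathcal E$, and apply $\theta_e$ to $[\beta_1,A_2]=1$. We find that an element of $N_1e$ commutes with $A_2$. By Step 1, so does $e$. Applying the automorphisms $\mu_2^w$, which fix $e$, we see that $e$ centralises $N_2$. The centraliser of $N_2$ is normal, so it contains $F_0$. The same holds for $N_1$, since a symplectic automorphism exchanges $A_1$ and $A_2$.

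Thus $F$ acts on $N$ through $L$, and we may write ${}^gx$ for $x \in N$ and $g \in L$. In particular $z_g=[\alpha_2,{}^g\beta_2]$ is well defined. Clearly $z_1=1$.

\medskip
\textbf{Step 3. The group $N_1 \cap N_2$ is central in $\Lambda$.} It centralises $N$ by Step 1. For $w \in F$, the automorphism $\mu_1^w$ is the identity on $N_2$. On $N_1$ it coincides with conjugation by $w$, because $L$ is abelian. So $N_1 \cap N_2$ also centralises $F$.

\medskip
\textbf{Step 4. The elements $z_g$ are central.} Consider the symplectic automorphism
\[
\alpha_1 \mapsto \alpha_1\alpha_2, \qquad \beta_1 \mapsto \beta_1, \qquad \alpha_2 \mapsto \alpha_2, \qquad \beta_2 \mapsto \beta_1^{-1}\beta_2 .
\]
Apply it to the relations $[\alpha_1,{}^g\alpha_2]=1$ and $[\alpha_1,{}^g\beta_2]=1$. Since $N_1$ and $N_2$ commute, we obtain
\begin{equation}\label{key}
[\alpha_2,{}^g\alpha_2]=1, \qquad [\alpha_1,{}^g\beta_1^{-1}]\cdot z_g=1 .
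\end{equation}
The second relation shows that $z_g \in N_1 \cap N_2$. So the subgroup $Z_0$ generated by the $z_g$ is central in $\Lambda$, and $[\alpha_1,{}^g\beta_1]=z_g$.

To the last equality apply the symplectic automorphism $(\alpha_1,\beta_1) \mapsto (\beta_1,\alpha_1^{-1})$ that fixes $A_2$, and hence fixes $z_g$. This gives
\[
z_g=[\beta_1,{}^g\alpha_1^{-1}]=[{}^g\alpha_1,\beta_1]=[\alpha_1,{}^{g^{-1}}\beta_1]=z_{g^{-1}}.
\]
Symplectic automorphisms also carry the first relation in (\ref{key}) to $[x,{}^gx]=1$ for each $x \in \{\alpha_1,\beta_1,\alpha_2,\beta_2\}$. We now know the commutators of all pairs of generators ${}^gx$ of $N$, and they lie in $Z_0$. Together with Step 2, this shows that $N/Z_0$ is central in $\oK/Z_0$.

\medskip
\textbf{Step 5. One has $Z=Z_0$.} Let $e \in \mathcal E$ and $w \in F$. Since $\theta_e$ preserves $\phi$, we have $\theta_e(w) \in \oK w$. By Step 4, the elements ${}^{\theta_e(w)}\beta_2$ and ${}^w\beta_2$ differ by an element of the central subgroup $Z_0$. As $\theta_e$ fixes $A_2$, it fixes $[\alpha_2,{}^w\beta_2]$.

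Therefore $\theta_e$ induces an automorphism of $\oK/Z_0$, and it preserves the centre of this group. The centre contains $\beta_1$ and $N_1$, so it contains $e$. It is normal in $\Lambda/Z_0$, so it contains $F_0$. Since $\oK=NF_0$, the group $\oK/Z_0$ is abelian. Hence $Z \subseteq Z_0$, and the opposite inclusion is clear.
\end{proof}

\subsection{The centre of $\pi_1(X)$}\label{centre subsec}

The classes of $\alpha_2$ and $\beta_2$ in $M$ are carried by one lift of $U_2$. Hence
\begin{equation}\label{dual}
g\alpha_2 \cdot g'\beta_2=
\begin{cases} 1 & \text{if } g=g',\\ 0 & \text{otherwise.}\end{cases}
\end{equation}
Theorem \ref{main} follows from (\ref{seq}) and the next statement.

\begin{thrm}\label{final}
The centre of $G=\pi_1(X)$ equals $Z$. It is free abelian, with basis the elements $z_g$ indexed by the pairs $\{g,g^{-1}\}$ of non-trivial elements of $L$. The group $\Lambda$ is finitely generated and solvable, and it contains $\Z \wr \Z$.
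\end{thrm}
\begin{proof}
For non-trivial $g,g' \in L$ one has
\[
\zeta_g(z_{g'})=g\alpha_2 \cdot g'\beta_2+\alpha_2 \cdot gg'\beta_2 .
\]
The group $L$ is torsion-free, so by (\ref{dual}) this equals $1$ if $g'=g^{\pm1}$, and $0$ otherwise. Together with Proposition \ref{structure}, this shows that the $z_g$ form a basis of $Z$ and that the $\zeta_g$ are the corresponding coordinates.

By Lemma \ref{exact}, conjugation by an element of $G$ acts on $\Lambda$ through $\Gamma_*$. It preserves $\oK$, and hence $Z$. By Lemma \ref{zeta}(1) it preserves all the coordinates $\zeta_g$. Therefore $Z$ is central in $G$.

Conversely, let $x$ be central in $G$. The group $\pi_1(B)$ has trivial centre, so $x \in \Lambda$. The element $\phi(x)$ acts trivially on $M \neq 0$, so $x \in \oK$ by Lemma \ref{no fixed}. The class of $x$ in $M$ is fixed by $L$, so it vanishes by the same lemma. Thus $x \in Z$.

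The group $\Lambda$ is a quotient of $\Pi$, and it has the normal series $1 \subset Z \subset \oK \subset \Lambda$ with abelian factors. The conjugates of $\alpha_2$ by the powers of $a_1$ commute by (\ref{key}), and they are linearly independent in $M$ by (\ref{dual}). So $\alpha_2$ and $a_1$ generate $\Z \wr \Z$.
\end{proof}

\subsection{Automorphisms and finite quotients}\label{cor subsec}

It remains to prove Corollary \ref{maincor}. Put $G_1=\pi_1(X \times E)=G \times \Z^2$.

\begin{lemma}\label{signed}
For every $\theta \in \Aut(G_1)$ there are $\sigma \in \Aut(L)$ and $n=\pm 1$ such that $\theta(z_g)=z_{\sigma(g)}^{\,n}$ for all $g$.
\end{lemma}
\begin{proof}
The automorphism $\theta$ acts on the quotient of $G_1$ by its centre, which is $G/Z$. The largest solvable normal subgroup of this quotient is $\Lambda/Z$. By Lemma \ref{no fixed}, the subgroup $M \subset \Lambda/Z$ is the centraliser in $\Lambda/Z$ of its derived subgroup. So $\theta$ induces an automorphism $\sigma$ of $L$ and a $\sigma$-semilinear automorphism of $M$. It preserves $\oK \times \Z^2$ and its derived subgroup $Z$, and it is compatible with the commutator map $\kappa \colon M \times M \to Z$.

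Write $Z$ additively, and let $z \colon \Z[L] \to Z$ be the linear map $g \mapsto z_g$. Its kernel is the direct sum of the constants and of the elements that are antisymmetric under $g \mapsto g^{-1}$. Comparing coordinates, we find
\[
\kappa(u,v)=z(\langle u,v\rangle), \qquad \text{where } \langle u,v \rangle:=\sum_{g \in L}(gu \cdot v)\,g .
\]
The pairing $\langle u,v \rangle$ is $\Z[L]$-linear in $v$, and $\langle \alpha_2,\beta_2\rangle=1$. Put $t=\langle \theta\alpha_2,\theta\beta_2\rangle$. For every $r \in \Z[L]$ we get
\[
\theta(z(r))=\theta(\kappa(\alpha_2,r\beta_2))=z(\sigma(r)t).
\]

Taking $r=1$, we see that $t=n+t'$, with $n \in \Z$ and $t'$ antisymmetric. Now take $r$ non-zero and antisymmetric. Then $\sigma(r)t'$ is symmetric and lies in the kernel of $z$, so it is a constant. Its augmentation is zero, so it vanishes. Since $\Z[L]$ is a domain, $t'=0$. Finally, $n=\pm 1$ because $\theta(Z)=Z$.
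\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
(1) Let $Z_d \subset Z$ be generated by the elements $z_{g^i}$, where $g \in L$ is primitive and $1 \le i \le d$. By Lemma \ref{signed}, every automorphism of $G_1$ preserves $Z_d$. So the stabilisers of the central subgroups $Z_d \times \Z^2$ form an increasing sequence of subgroups of $\Aut(G_1)$. They contain the inner automorphisms. Their union is the whole group, because every automorphism maps $\Z^2$ into $Z_d \times \Z^2$ for some $d$.

Each of these stabilisers is proper. Indeed, if $z_g \notin Z_d$, then
\[
(x,i,j) \mapsto (xz_g^{\,i},i,j)
\]
is an automorphism of $G \times \Z^2$ that does not preserve $Z_d \times \Z^2$. Hence $\Out(G_1)$ is an increasing union of proper subgroups, and it is not finitely generated.

(2) Let $n \ge 3$ be odd. Let $S_n \to S$ be the cover with group $L_n=L/L^n$, and put $K_n=\pi_1(S_n)$. The group $[K_n,K_n]/[K_n,[K_n,K_n]]$ is the quotient of $\bigwedge^2H_1(S_n,\Z)$ by the symplectic class. Define forms $\omega_g$ on $H_1(S_n,\Z)$ as in subsection \ref{inv subsec}, one for each of the $(n^2-1)/2$ pairs $\{g,g^{-1}\}$ of non-trivial elements of $L_n$. The analogue of (\ref{dual}) shows that they are linearly independent, already on the bivectors $\alpha_2 \wedge g'\beta_2$.

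The integral combinations of these forms that vanish on the symplectic class form a lattice of rank $r \ge (n^2-3)/2$. They define homomorphisms $[K_n,K_n] \to \Z$; let $R_n$ be their common kernel. The proof of Lemma \ref{zeta} shows that $R_n$ is $\Gamma_*$-invariant and contains $R$. So $G$ has a quotient $G_n$ that fits into an exact sequence
\[
1 \to \Pi/R_n \to G_n \to \pi_1(B) \to 1.
\]
The group $\Pi/R_n$ is finitely generated and virtually nilpotent, and the image of $Z$ in it is isomorphic to $\Z^r$. The closure of this image in the profinite completion of $\Pi/R_n$ is $\widehat{\Z}^r$. Surface groups are good in the sense of Serre, so this completion embeds in $\widehat{G}_n$ \cite[Chapter I, \S 2.6]{Serre}.

Thus the centre of $\widehat G=\pi_1^{\text{\'et}}(X)$ has a subquotient $\widehat{\Z}^r$ for arbitrarily large $r$. This is impossible for a topologically finitely generated abelian profinite group.
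\end{proof}

\end{document}
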